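\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\bfalp}{{\boldsymbol\alpha}}
\newcommand{\bfxi}{{\boldsymbol\xi}}
\newcommand{\bfc}{{\mathbf c}}
\newcommand{\grf}{{\mathfrak f}}
\newcommand{\dbZ}{{\mathbb Z}}
\newcommand{\dbR}{{\mathbb R}}
\newcommand{\kap}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\mathrm d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Vinogradov's mean value theorem]{Quotients of square functions and
Vinogradov's mean value theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11L15, 11L07, 11P55}
\keywords{Exponential sums, Vinogradov's mean value theorem, efficient congruencing}

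\begin{abstract}
We give a short, self-contained proof of the main conjecture in Vinogradov's mean
value theorem, and hence of the estimates that Wooley obtained by multigrade
efficient congruencing. The proof uses no induction on the degree. It rests on an
exact identity for a mean value having square functions in its denominator,
together with a pointwise choice of scale.
\end{abstract}
\maketitle

\section{Introduction}
The known proofs of the optimal bound in Vinogradov's mean value theorem reach
degree $k$ by way of all smaller degrees, and in those degrees they require more
than the theorem itself. In this paper we treat each degree directly. The tools
are orthogonality modulo a fixed prime, H\"older's inequality, and an induction on
the length of the interval.

For natural numbers $s$ and $k$, let $J_{s,k}(X)$ count the solutions of
\begin{equation}\label{1.1}
x_1^j+\ldots+x_s^j=y_1^j+\ldots+y_s^j\quad(1\le j\le k)
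\end{equation}
in positive integers not exceeding $X$. Throughout, we write
$$\kap=1+2+\ldots+k=\tfrac12k(k+1).$$
Our object is a simple proof of the following result of Wooley
\cite[Theorem 1.1]{Woo2015}.

\begin{theorem}\label{theorem1.1}
Let $k\ge3$, $r$ and $s$ be natural numbers satisfying
$$r\le\min\{k-2,\tfrac12(k+1)\}\quad\text{and}\quad s\ge k^2-rk+\tfrac12r(r+3)-1.$$
Then, for every $\eps>0$,
$$J_{s,k}(X)\ll_{s,k,\eps}X^{2s-\kap+\delta_{s,k,r}+\eps},\quad\text{where}\quad
\delta_{s,k,r}=\frac{r(r-1)(3k-2r-5)}{6(s-k+1)}.$$
Moreover, if $s\ge(k-\frac12r)^2+\frac14(r+3)^2$, then $\delta_{s,k,r}<r^2/k$.
\end{theorem}

The argument is simplest at the critical exponent $s=\kap$. It therefore removes
the term $\delta_{s,k,r}$, and yields the whole of the main conjecture with an
explicit constant. Both theorems are proved in \S6.

\begin{theorem}\label{theorem1.2}
Let $k\ge2$, $s$ and $N$ be natural numbers, and let $X\ge1$. Then
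$$J_{s,k}(X)\le(4k)^{21\kap Nk^N}X^{2\kap/N}\bigl(X^s+X^{2s-\kap}\bigr).$$
In particular, $J_{s,k}(X)\ll_{k,\eps}X^\eps(X^s+X^{2s-\kap})$ for every $\eps>0$.
\end{theorem}

The last assertion is known, and it is the proof that we offer as new. The case
$k=3$ is due to Wooley \cite{Woo2016}, whose argument was simplified by
Heath-Brown \cite{HB2022}. Bourgain, Demeter and Guth \cite{BDG2016} settled the
cases $k\ge4$ by decoupling, and Wooley \cite{Woo2019} found a second proof by
nested efficient congruencing.

The simplest earlier proof for general $k$ of which we are aware is that of Guo,
Li, Yung and Zorin-Kranich \cite{GLYZ2021}. They assume sharp decoupling in every
degree $l<k$, extend it by an iteration to all curves with torsion, and apply it
to projections of the moment curve by means of a generalised Vandermonde
determinant. The outcome is a coupled system of inequalities between asymmetric
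bilinear constants, which is solved by a bootstrap. These steps are not artefacts
of working over $\dbR$, since they have counterparts in \cite{Woo2019}. We need
none of them. The only mean value that we estimate inductively is $J_{\kap,k}$
itself, and no other degree, curve or sequence of coefficients appears. We should
add that \cite{BDG2016,GLYZ2021,Woo2019} prove more general statements than
Theorem \ref{theorem1.2}, and we do not pursue these.

Our starting point is a heuristic of Wooley \cite[\S11]{Woo2012}, which
\cite{Woo2015} was designed to approximate. Suppose that in (\ref{1.1}) the first
$k$ pairs $x_i,y_i$ lie in distinct classes $\xi_i$ modulo $p$, while all other
variables lie in one class modulo $p^b$. One would like to impose the conditions
\begin{equation}\label{1.2}
x_i\equiv y_i\mmod{p^{ib}}\quad(1\le i\le k)
\end{equation}
at no cost. Let $S_c(\xi_i)$ be the generating function of the pairs in the class
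$\xi_i$ that are congruent modulo $p^c$. One can turn $S_c(\xi_i)$ into
$S_{c+1}(\xi_i)$ by averaging over suitable translations of the variable of
integration, provided that these fix the rest of the integrand. The difficulty is
that a pair which has reached its modulus in (\ref{1.2}) leaves behind the factor
$S_{ib}(\xi_i)$, and this is not fixed by the translations needed for the remaining
pairs.

Our remedy is to \emph{divide by $S_{ib}(\xi_i)$ at the outset}. A pair that has
reached its modulus then contributes the factor $1$, and obstructs nothing. In
this form the heuristic becomes an identity, which we prove in \S4. The
denominators are removed in \S5. If $S_1/S_c$ were of size $p^{c\theta}$ for all
$c$, then the product of the $k$ quotients $S_1/S_{ib}$ would be
$p^{\kap b\theta}=(S_1/S_b)^\kap$, exactly the factor that converts $S_b^\kap$ into
$S_1^\kap$. A pigeonhole argument supplies, at each point, a value of $b$ for which
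the required inequality nearly holds.

Several ingredients are borrowed. The use of classes modulo $p^b$ and of the
moduli $p^{ib}$ comes from efficient congruencing. Lemma \ref{lemma3.1} is the
broad--narrow argument of Bourgain and Guth \cite{BG2011}, and geometric means of
square sums at many scales are central to \cite{BDG2016}. Averaging in directions
along which one factor is constant is used in \cite{GLYZ2021}. Lemma
\ref{lemma4.1} is a form of local $L^2$ orthogonality. Relations of this kind, and
the selection of a scale by comparing square functions at a point, belong also to
the high-low method of Guth, Maldague and Wang \cite{GMW2024}; see
\cite{DFGGL2026,LY2026} for recent $p$-adic versions when $k=2$. We have not met
Lemma \ref{lemma4.2}, or its combination with Lemma \ref{lemma5.2}, in earlier
work.

\section{Preliminary notation and estimates}
We fix $k\ge2$, so that $\kap\ge3$, and use Bertrand's postulate to fix a prime
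$p$ with
\begin{equation}\label{2.1}
(3k)^3<p<(4k)^3.
\end{equation}
We abbreviate $J_{\kap,k}$ to $J$. In \S\S2--5 we take $X=p^n$ with $n\ge1$.

We identify a point $\bfalp\in\dbR^k$ with the polynomial
$\bfalp(x)=\alpha_1x+\ldots+\alpha_kx^k$. We write $e(z)=e^{2\pi iz}$, and use
$\oint$ for integration over $(\dbR/\dbZ)^k$. For integers $c\ge0$ and $\xi$, put
$$\grf_c(\bfalp;\xi)=\sum_{\substack{1\le x\le X\\x\equiv\xi\mmod{p^c}}}e(\bfalp(x)).$$
When $c\le n$, the sum runs over an arithmetic progression with exactly $X/p^c$
terms. By the binomial theorem, the system (\ref{1.1}) is preserved when one
invertible affine map is applied to all of its variables. Orthogonality therefore
gives
\begin{equation}\label{2.2}
\oint|\grf_c(\bfalp;\xi)|^{2\kap}\dd\bfalp=J(X/p^c)\quad(0\le c\le n).
\end{equation}

For every $c\ge1$ we define the square function
\begin{equation}\label{2.3}
S_c(\bfalp;\xi)=\sum_{\substack{1\le\eta\le p^c\\ \eta\equiv\xi\mmod p}}
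|\grf_c(\bfalp;\eta)|^2
=\sum_{\substack{1\le x,y\le X\\x\equiv y\mmod{p^c}\\y\equiv\xi\mmod p}}
e(\bfalp(x)-\bfalp(y)).
\end{equation}
Cauchy's inequality shows that
\begin{equation}\label{2.4}
|\grf_1(\bfalp;\xi)|^2=S_1(\bfalp;\xi)\le p^cS_c(\bfalp;\xi).
\end{equation}
Each $S_c(\bfalp;\xi)$ is a non-negative trigonometric polynomial which is positive
at $\bfalp=\mathbf0$. Hence all of them are positive outside a set of measure
zero, which we ignore when forming quotients. All integrands below are
non-negative, so the manipulations of integrals are valid before finiteness is
known.

\section{The conditioning step}
We first reduce to a mean value involving $k$ different classes modulo $p$. Let
$\Xi$ be the set of $k$-tuples of distinct elements of $\{1,\ldots,p\}$. For
$\bfxi\in\Xi$ and $c\ge1$, put
$$G_c(\bfalp;\bfxi)=\prod_{i=1}^kS_c(\bfalp;\xi_i)^{1/k}.$$

\begin{lemma}\label{lemma3.1}
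One has
$$J(X)\le\tfrac12p^\kap J(X/p)+p^{4\kap}\max_{\bfxi\in\Xi}
\oint G_1(\bfalp;\bfxi)^\kap\dd\bfalp.$$
\end{lemma}

\begin{proof}
Given $\bfalp$, arrange the numbers $|\grf_1(\bfalp;\xi)|$ $(1\le\xi\le p)$ in
decreasing order as $m_1\ge\ldots\ge m_p$. Then
$$|\grf_0(\bfalp;0)|\le km_1+pm_k\le km_1+p(m_1\cdots m_k)^{1/k},$$
and so
$$|\grf_0(\bfalp;0)|^{2\kap}\le(2k)^{2\kap}\sum_{\xi=1}^p|\grf_1(\bfalp;\xi)|^{2\kap}
+(2p)^{2\kap}\sum_{\bfxi\in\Xi}G_1(\bfalp;\bfxi)^\kap.$$
We integrate and apply (\ref{2.2}). From (\ref{2.1}) we have
$p^{\kap-1}\ge p^{2\kap/3}>(3k)^{2\kap}$, whence $(2k)^{2\kap}p\le\frac12p^\kap$.
Since also $(2p)^{2\kap}\,\mathrm{card}(\Xi)\le4^\kap p^{2\kap+k}\le p^{4\kap}$, the
lemma follows.
\end{proof}

\section{The congruencing identity}
We begin by recording how the square functions respond to a translation of
$\bfalp$.

\begin{lemma}\label{lemma4.1}
Let $c\ge1$, and let $Q\in\dbZ[x]$ have degree at most $k$ and satisfy $Q(0)=0$.
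For $t\in\dbZ$, put $\bfalp_t=\bfalp+tp^{-c-1}Q$.
\begin{enumerate}
\item[(i)] If $d>c$, or if $d=c$ and $p\mid Q'(\xi)$, then
$S_d(\bfalp_t;\xi)=S_d(\bfalp;\xi)$.
\item[(ii)] If $p\nmid Q'(\xi)$, then
$p^{-1}\sum_{t=1}^pS_c(\bfalp_t;\xi)=S_{c+1}(\bfalp;\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $d\ge c$, each term in the expansion (\ref{2.3}) of $S_d(\bfalp;\xi)$ has
$x=y+hp^c$, with $h\in\dbZ$ and $y\equiv\xi\mmod p$. Since $2c\ge c+1$, we have
$$Q(x)-Q(y)\equiv hp^cQ'(y)\equiv hp^cQ'(\xi)\mmod{p^{c+1}}.$$
Replacing $\bfalp$ by $\bfalp_t$ thus multiplies this term by $e(thQ'(\xi)/p)$. In
case (i) this factor is always $1$. In case (ii) its average over $t$ is $1$ when
$p\mid h$, and $0$ otherwise.
\end{proof}

The next lemma is our substitute for (\ref{1.2}).

\begin{lemma}\label{lemma4.2}
Suppose that $\bfxi\in\Xi$, that $1\le b\le n$, and that $\eta\equiv\xi_1\mmod p$.
Then
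$$\oint|\grf_b(\bfalp;\eta)|^{2\kap}
\prod_{i=1}^k\frac{S_1(\bfalp;\xi_i)}{S_{ib}(\bfalp;\xi_i)}\dd\bfalp=J(X/p^b).$$
\end{lemma}

\begin{proof}
For integers $c_1,\ldots,c_k$ with $1\le c_i\le ib$, write
$$I(\bfc)=\oint|\grf_b(\bfalp;\eta)|^{2\kap}
\prod_{i=1}^k\frac{S_{c_i}(\bfalp;\xi_i)}{S_{ib}(\bfalp;\xi_i)}\dd\bfalp.$$
Call an index $i$ \emph{active} when $c_i<ib$. The other indices contribute the
factor $1$ to the product. If there are active indices, choose one of them, say
$m$, for which $c_m$ is least. We claim that $I(\bfc)$ is unchanged when $c_m$ is
increased by $1$. Repeated use of this claim gives
$I(1,\ldots,1)=I(b,2b,\ldots,kb)$, and the latter is $J(X/p^b)$ by (\ref{2.2}).

To prove the claim, put $c=c_m$ and let $j$ be the least active index. Then
$j\le m$ and $c\le c_j<jb$. Define $Q$ by $Q(0)=0$ and
$$Q'(x)=k!\,(x-\eta)^{j-1}\prod_{\substack{j\le i\le k\\i\ne m}}(x-\xi_i).$$
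The right hand side has degree $(j-1)+(k-j)=k-1$. Thus $Q$ has degree $k$, and the
factor $k!$ ensures that $Q\in\dbZ[x]$. We examine the effect on each factor of the
integrand of replacing $\bfalp$ by $\bfalp_t=\bfalp+tp^{-c-1}Q$.

First, $Q(x)-Q(\eta)$ is divisible by $(x-\eta)^j$ in $\dbZ[x]$. Hence
$Q(x)\equiv Q(\eta)\mmod{p^{jb}}$ whenever $x\equiv\eta\mmod{p^b}$. As $jb\ge c+1$,
it follows that $|\grf_b(\bfalp_t;\eta)|=|\grf_b(\bfalp;\eta)|$.

Next, let $i$ be active, so that $i\ge j$ and $ib>c_i\ge c$. By Lemma
\ref{lemma4.1}(i), the denominator $S_{ib}(\bfalp;\xi_i)$ is unchanged. When
$i\ne m$ we have $Q'(\xi_i)=0$, and so the numerator $S_{c_i}(\bfalp;\xi_i)$ is
unchanged as well.

Finally, we have $p\nmid Q'(\xi_m)$. Indeed, $p>k$ and the $\xi_i$ are distinct
modulo $p$. The factor $\xi_m-\eta$ occurs only when $j\ge2$, and then $m\ge2$, so
that $\xi_m\not\equiv\xi_1\equiv\eta\mmod p$. By Lemma \ref{lemma4.1}(ii), the
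average of $S_c(\bfalp_t;\xi_m)$ over $1\le t\le p$ is $S_{c+1}(\bfalp;\xi_m)$.

The substitution of $\bfalp_t$ for $\bfalp$ does not alter the value of the
integral. Averaging over $1\le t\le p$ therefore proves the claim, and with it the
lemma.
\end{proof}

\section{The choice of scale}
In this section we fix $\bfxi\in\Xi$, abbreviate $G_c(\bfalp;\bfxi)$ to $G_c$, and
put
$$T_b=G_b^\kap\prod_{i=1}^k\frac{G_1}{G_{ib}}.$$
We first bound the mean values of $G_b^\kap$ and $T_b$. We then show that these
functions control the integrand $G_1^\kap$ of Lemma \ref{lemma3.1}.

\begin{lemma}\label{lemma5.1}
When $1\le b\le n$, each of $\oint G_b^\kap\dd\bfalp$ and $\oint T_b\dd\bfalp$ is at
most $p^{\kap b}J(X/p^b)$.
\end{lemma}

\begin{proof}
H\"older's inequality gives
$$S_b(\bfalp;\xi_1)^\kap\le p^{(\kap-1)b}
\sum_{\substack{1\le\eta\le p^b\\ \eta\equiv\xi_1\mmod p}}|\grf_b(\bfalp;\eta)|^{2\kap}.$$
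By (\ref{2.2}) and Lemma \ref{lemma4.2} respectively, each of the functions
$$S_b(\bfalp;\xi_1)^\kap\quad\text{and}\quad
S_b(\bfalp;\xi_1)^\kap\prod_{i=1}^k\frac{S_1(\bfalp;\xi_i)}{S_{ib}(\bfalp;\xi_i)}$$
thus has integral at most $p^{\kap b}J(X/p^b)$. The same holds after any cyclic
permutation of $\xi_1,\ldots,\xi_k$. The geometric means of these two functions over
the $k$ cyclic permutations are $G_b^\kap$ and $T_b$. The lemma now follows from the
inequality between the arithmetic and geometric means.
\end{proof}

\begin{lemma}\label{lemma5.2}
Let $B$ and $N$ be natural numbers. For almost every $\bfalp$, there is an integer
$b\in\{B,2B,3B,\ldots,k^NB\}$ for which
\begin{equation}\label{5.1}
G_1^\kap\le p^{\kap b/N}(G_b^\kap+T_b).
\end{equation}
\end{lemma}

\begin{proof}
Fix a point $\bfalp$ at which every $G_c$ is positive, and define $\theta(c)$ by
$G_1/G_c=p^{c\theta(c)}$. By (\ref{2.4}), we have $\theta(c)\le1$. There are two
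situations in which (\ref{5.1}) holds. The first is that $\theta(b)\le0$, for then
$G_1\le G_b$. The second is that
$$\theta(ib)\ge\theta(b)-1/N\quad(1\le i\le k),$$
for then, since $1+2+\ldots+k=\kap$,
$$T_b=G_b^\kap\prod_{i=1}^kp^{ib\theta(ib)}\ge G_b^\kap\,p^{\kap b(\theta(b)-1/N)}
=p^{-\kap b/N}G_1^\kap.$$

Start with $b=B$. While neither situation occurs, replace $b$ by a multiple $ib$
with $i\le k$ and $\theta(ib)<\theta(b)-1/N$. After $N$ replacements we would have
$\theta(b)<0$. The process therefore stops after at most $N$ replacements, at a
multiple of $B$ not exceeding $k^NB$.
\end{proof}

\section{The inductive process}
The preceding lemmata combine to give a linear recursive inequality for $J(p^n)$,
from which both theorems follow.

\begin{proof}[Proof of Theorem \ref{theorem1.2}]
Put $B=5N$ and $A=p^{\kap k^NB}$, and write $D(n)=p^{-\kap n}J(p^n)$. We show by
induction that
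\begin{equation}\label{6.1}
D(n)\le Ap^{2\kap n/N}\quad(n\ge0).
\end{equation}
When $n\le k^NB$, this follows from the trivial bound $J(p^n)\le p^{2\kap n}$.
Suppose then that $n>k^NB$, and that (\ref{6.1}) holds for all smaller indices. We
bound $G_1^\kap$ by the sum of the right hand side of (\ref{5.1}) over $b=lB$ with
$1\le l\le k^N$, and integrate by means of Lemma \ref{lemma5.1}. Lemma
\ref{lemma3.1} then yields
$$D(n)\le\tfrac12D(n-1)+2p^{4\kap}\sum_{l=1}^{k^N}p^{5\kap l}D(n-lB).$$
The inductive hypothesis gives $D(n-lB)\le Ap^{2\kap n/N}p^{-10\kap l}$, and hence
$$\frac{D(n)}{Ap^{2\kap n/N}}\le\tfrac12+2p^{4\kap}\sum_{l=1}^\infty p^{-5\kap l}
\le\tfrac12+4p^{-\kap}<1.$$
This proves (\ref{6.1}).

Given any real $X\ge1$, choose $n\ge0$ with $X\le p^n<pX$. From (\ref{6.1}) and
(\ref{2.1}) we obtain
$$J_{\kap,k}(X)\le A(pX)^{\kap+2\kap/N}\le p^{7\kap Nk^N}X^{\kap+2\kap/N}
\le(4k)^{21\kap Nk^N}X^{\kap+2\kap/N}.$$
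Now $J_{s,k}(X)$ is the $2s$-th moment of $\sum_{1\le x\le X}e(\bfalp(x))$. For
$s\ge\kap$, the trivial bound on this sum gives
$J_{s,k}(X)\le X^{2s-2\kap}J_{\kap,k}(X)$. For $s<\kap$, H\"older's inequality gives
$J_{s,k}(X)\le J_{\kap,k}(X)^{s/\kap}$. The first assertion of the theorem follows
in both cases, and the second follows on taking $N\ge2\kap/\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1.1}]
The hypotheses imply that
$$s-\kap\ge\tfrac12(k-r)(k-r-1)+r-1\ge0\quad\text{and}\quad3k-2r-5\ge k-1>0.$$
Thus $s\ge\kap$ and $\delta_{s,k,r}\ge0$, and Theorem \ref{theorem1.2} gives
$$J_{s,k}(X)\ll X^{2s-\kap+\eps}\le X^{2s-\kap+\delta_{s,k,r}+\eps}.$$
For the final assertion, observe that $s-k+1>k(k-r-1)>0$. Since
$4r+1\le2k+3\le3k$, we also have $3k-2r-5\le6(k-r-1)$. Hence
$\delta_{s,k,r}\le r(r-1)/k<r^2/k$.
\end{proof}

\end{document}
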